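\documentclass[12pt,leqno,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[width=6.4in,height=8.5in]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\vp}{\varphi}
\newcommand{\tp}{\widetilde\varphi}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Laughlin states and conical singularities]{Laughlin states on the Riemann sphere with conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 81V70; Secondary 32L10, 60G55, 82B21}
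\keywords{Laughlin state, conical singularity, Bergman kernel function, gravitational anomaly}

\begin{abstract}
We study the Laughlin state at filling $1/3$ on a sphere with conical singularities of arbitrary angles, carrying Aharonov--Bohm fluxes. We prove that it has a universal scaling limit at each singularity. The charge and moment of inertia of the limit are those predicted by Can, Chiu, Laskin and Wiegmann from the gravitational anomaly. For flat metrics we determine the free energy up to $O(N^{-\infty})$. The results hold at every filling $1/m$ at which the Haldane pseudopotential is gapped.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:intro}

This paper describes how a fractional quantum Hall state behaves near a conical singularity. Let $X=\mathbb P^1$, let $m\geq1$ be an integer and let $L=\mathcal O(m(N-1))$. The Laughlin state of $N$ particles at filling $1/m$ is the holomorphic section
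\[
\Psi_N=\prod_{i<j\leq N}(z_i-z_j)^m
\]
of $L^{\boxtimes N}$. A Hermitian metric $h$ on $L$ and an area form $\omega$ determine a probability measure $\mu_N$ on $X^N$, proportional to $|\Psi_N|_h^2\,\omega^{\otimes N}$. Let $P_N\,\omega$ be the expectation of $\sum_i\delta_{z_i}$. We use the normalizations $dd^c=\frac{i}{2\pi}\partial\overline\partial$ and $dA=dd^c|z|^2$, so $dA$ is Lebesgue measure divided by $\pi$.

For $m=1$ the density $P_N$ is the Bergman kernel function of $H^0(X,L)$, whose asymptotics for smooth metrics are classical \cite{MM}. Coman, Klevtsov and Marinescu \cite{CKM} estimated it at a small distance from a singularity. They also found its profile at the singularity itself for the spindle with cone angle $2\pi a$. If $c_1(L,h)=p\omega+\nu\delta_0$ with $\nu<a$, and $y$ is the squared distance to the tip in magnetic units, then \cite[Theorem 5.3]{CKM} gives
\begin{equation}\label{e:ML}
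\frac{P_N}{p}\longrightarrow\frac1a\,y^{-\nu/a}e^{-y}E_{\frac1a,1-\frac\nu a}\big(y^{1/a}\big),
\end{equation}
where $E$ is the Mittag-Leffler function. Ameur, Kang and Seo \cite{AKS} proved universality results for such limits in the normal matrix model. The corresponding free energy was studied by Klevtsov \cite{Kl}.

The physical questions behind \eqref{e:ML} concern mainly $m>1$. Can, Chiu, Laskin and Wiegmann \cite{CCLW} predicted that the Laughlin state has a universal profile at a cone tip, and that the second moment of this profile measures the central charge
\[
c_m=1-3m .
\]
They also predicted that cone points enter the partition function as conformal primary fields; see also \cite{CW,Gr}. Their derivation combines a Ward identity \cite{ZW,CLW} with an unproved form of the two-point function. Numerical work appears in \cite{WTS}, and Landau levels on a cone were realized experimentally in \cite{Sch}.

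For $m>1$ the measure $\mu_N$ is a Coulomb gas at inverse temperature $2m$, with no determinantal structure. The fluctuation theorems known at all temperatures \cite{LS,BBNY} do not reach the scale of the profile. A fluid phase of the planar gas was obtained recently in \cite{BL}, by means of a Poincar\'e inequality. To our knowledge the predictions of \cite{CCLW} for cones have remained open for every $m>1$. We prove them in the following setting.

\medskip

(A) $\Sigma=\{x_j\}\subset X$ is finite and $\omega$ is a smooth metric of area $1$ on $X\setminus\Sigma$. There are $a_j>0$, $\kappa>0$ and coordinates $\zeta_j$ centered at $x_j$ in which
\[
\omega=e^{u_j}dd^c|\zeta_j|^{2a_j},\qquad |D^ku_j|\leq C_k|\zeta_j|^{\kappa-k}\quad(k\geq0).
\]

(B) $c_1(L,h)=p\omega+\sum\nu_j\delta_{x_j}$, where the real numbers $\nu_j<a_j$ are fixed and $p=m(N-1)-\sum\nu_j$. Thus $h$ is comparable to $|\zeta_j|^{-2\nu_j}$ near $x_j$.

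\smallskip

(C) The Haldane pseudopotential for filling $1/m$ has a uniform spectral gap on the plane and on the round sphere, in the sense of \eqref{e:gap}.

\medskip

Condition (C) involves only $m$. It is trivial for $m=1$, and it was recently proved for $m=3$ in \cite{OA}; see Theorem \ref{T:OA}. \emph{The three theorems below are therefore unconditional for $m=1$ and $m=3$.} For other $m$ they are conditional on (C). We do not treat cusps or surfaces of higher genus.

\begin{Theorem}\label{T:1}
Assume (C). For all $a>0$ and $\nu<a$ there is a rotation invariant point process $\cL_{a,\nu}$ on $\C$, depending only on $m,a,\nu$, with the following property. If (A) and (B) hold, then in the coordinate $Z=p^{1/(2a_j)}\zeta_j$ the particles of $\mu_N$ converge to $\cL_{a_j,\nu_j}$ in total variation on bounded sets. If $\rho_{a,\nu}\,dd^c|Z|^{2a}$ is the intensity of $\cL_{a,\nu}$, then $P_N/p\to\rho_{a_j,\nu_j}(Z)$ locally uniformly for $Z\neq0$. Moreover,
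\[
\rho_{a,\nu}(Z)=\frac1m+O(|Z|^{-\infty})\quad\text{as }Z\to\infty .
\]
\end{Theorem}

Put $y=|Z|^{2a}$, and let $\sigma_{a,\nu}=(\rho_{a,\nu}-\frac1m)\,dd^cy$ be the excess density.

\begin{Theorem}\label{T:2}
Assume (C). Then $\int\sigma_{a,\nu}=Q$ and $\int y\,\sigma_{a,\nu}=Q+\Delta$, where
\begin{equation}\label{e:QD}
Q=\frac{1-a}{2}+\frac\nu m\,,\qquad
\Delta=\frac{c_m}{24}\Big(\frac1a-a\Big)-\frac{\nu(\nu+m)}{2ma}\,.
\end{equation}
\end{Theorem}

These are the sum rules \cite[(14), (15)]{CCLW}. The gravitational spin allowed there amounts to a shift of $\nu$.

We turn to flat metrics. Let $x_j\in\C$, put $\alpha_j=1-a_j$, and suppose that $\sum\alpha_j=2$. Set
\[
b(z)=A\prod_j|z-x_j|^{-2\alpha_j},\qquad U(z)=\int\log|z-w|^2\,b(w)\,dA(w),
\]
where $A$ is determined by $\int b\,dA=p$. The partition function is
\[
\mathcal Z_N=\frac1{N!}\int_{\C^N}|\Psi_N|^2\prod_{i=1}^N\Big(e^{-U(z_i)}\prod_j|z_i-x_j|^{-2\nu_j}\,b(z_i)\,dA(z_i)\Big).
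\]

\begin{Theorem}\label{T:3}
Assume (C), and define $Q_j,\Delta_j$ by \eqref{e:QD}. Then, locally uniformly in the distinct points $x_j$ and the fluxes $\nu_j<a_j$,
\begin{align*}
\log\mathcal Z_N={}&-\frac1{2m}\int Ub\,dA-\sum_jQ_jU(x_j)+\Big(\frac p2-\sum_j\Delta_j\Big)\log A+f_mN\\
&+\sum_{j<k}\Theta_{jk}\log|x_j-x_k|^2+C+O(N^{-\infty}),
\end{align*}
where
\[
\Theta_{jk}=\alpha_k\Delta_j+\alpha_j\Delta_k-\frac{c_m}{12}\,\alpha_j\alpha_k-\frac{\nu_j\nu_k}{m}\,.
\]
Here $f_m$ depends only on $m$, and $C$ only on $m$, the angles and the fluxes.
\end{Theorem}

Since $A$ is proportional to $p$, the point $x_j$ contributes $-\Delta_j\log N$, as a primary field of dimension $\Delta_j$ should in the convention of \cite{CCLW}. Without fluxes, $\Theta_{jk}=\frac{c_m}{24}\alpha_j\alpha_k(a_j^{-1}+a_k^{-1})$. This is the exponent \cite[(38)]{CCLW}, from which the exchange statistics of cone points is read off there.

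The proofs do not require a spectral gap on the cone. We round off each tip over a large but fixed number of magnetic lengths, and carry the gap from the plane to the resulting curved surface. This yields decay of correlations, which survives when the tips are restored. For these two steps we adapt the method of Knabe \cite{Kn}, with weights as in Gosset--Mozgunov \cite{GM}, and the detectability lemma \cite{AALV,AAV}. (Stability of the gap on the round sphere under weak potentials was proved in \cite{OA2}.) The anomaly then comes from the dilation Ward identity, as proposed in \cite{CCLW}, by a direct evaluation of its two-point term.

Section \ref{S:prelim} introduces the weights and the local constraints that we use. Section \ref{S:decay} establishes the decay of correlations. Theorems \ref{T:1} and \ref{T:2} are proved in Section \ref{S:main} and illustrated in Section \ref{S:appl}. Theorem \ref{T:3} is proved in Section \ref{S:flat}.

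\section{Preliminaries}\label{S:prelim}

\subsection{Weights}\label{SS:w}
If $e$ is the standard frame of $L$, we define the \emph{weight} $\vp$ by $|e|_h^2\,\omega=e^{-\vp}dA$. We write $\mu_\vp$, $\E_\vp$, $\Cov_\vp$ for the associated measure, expectation and covariance. A change of coordinate or frame adds a harmonic function to $\vp$. So $dd^c\vp$ is a measure on $X$. It has mass $m(N-1)+2$ and it determines $\mu_\vp$.

Fix $\Sigma\neq\emptyset$ and the $a_j$. A regular point may be added to $\Sigma$, with $a_j=1$ and $\nu_j=0$. Let $d$ be the chordal distance. For $\ve_j\in(0,1]$ put
\[
\lambda_j=\big(d(\cdot,x_j)^2+\ve_j^2\big)^{1/2},\qquad b_\ve=N\prod_j\lambda_j^{2a_j-2},\qquad r=N^{1/2}\prod_j\lambda_j^{a_j}.
\]
A smooth weight with $dd^c\vp=b\,\omega_{FS}$ is \emph{admissible} if, for some $\ve=(\ve_j)$,
\[
\Lambda^{-1}\leq b/b_\ve\leq\Lambda,\qquad|\nabla\log b|\leq\Lambda\Big/\prod_j\lambda_j,\qquad N\ve_j^{2a_j}\geq T .
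\]
The constants $\Lambda,T$ do not depend on $N$, and $T$ is always taken sufficiently large in terms of the other data. We shall enlarge $\Lambda$ finitely many times, by amounts independent of $T$. Constants $c,C$ in estimates for admissible weights are independent of $N$ and $T$. All estimates in the paper are uniform when the data vary in compact families.

Distances and balls $B(x,R)$ refer to the magnetic metric $\vp_{z\bar z}|dz|^2$, and $K^t$ is the open $t$-neighborhood of $K$. The definitions show that $r$ is $C$-Lipschitz and that
\begin{equation}\label{e:r}
r\geq cT^{1/2},\qquad\int_Xr^{-3}\,dd^c\vp\leq CT^{-1/2}.
\end{equation}
If $R\leq c\,r(x)$, a multiple $\xi$ of the stereographic coordinate centered at $x$ and a suitable frame give
\begin{equation}\label{e:chart}
\vp_{\xi\bar\xi}=1+O(R/r(x)),\qquad\vp=|\xi|^2+O(R^3/r(x))\quad\text{on }D_R=\{|\xi|<R\}.
\end{equation}
The second estimate follows from the first by solving a Dirichlet problem.

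Every admissible weight is joined to the round one by a path of admissible weights, with a larger $\Lambda$. First interpolate linearly from $b$ to a multiple of $b_\ve$. Then increase the $\ve_j$ to $1$, keeping the total mass fixed. Finally interpolate linearly to a constant. We call this the \emph{standard path}.

A weight $\vp$ is \emph{tame} if it equals an admissible weight $\tp$ outside discs of chordal radius $O(\ve_j)$ about some of the $x_j$, called \emph{caps}, and if for each cap
\[
N\ve_j^{2a_j}\leq C,\qquad\tp-\vp=(s_j-1)\log\big(d(\cdot,x_j)^2/\ve_j^2\big)+O(1)\ \text{ on the cap},
\]
with a fixed $s_j>0$. Constants concerning caps may depend on $T$. For a tame weight we measure distances with $\tp$. From now on $\vartheta$ is a fixed smooth radial cutoff, equal to $1$ on the unit disc and supported in the disc of radius $2$.

\begin{Lemma}\label{L:tame}
Under (A) and (B) the weight $\vp$ is tame for large $N$, with $s_j=a_j-\nu_j$ and with $\Lambda$ independent of $T$.
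\end{Lemma}

\begin{proof}
We work near $x_j$ and drop the index. Decrease $\kappa$ so that $2a+\kappa\notin\mathbb Z$. The equation $dd^cv=(e^u-1)dd^c|\zeta|^{2a}$ has a local solution with $|D^kv|\leq C_k|\zeta|^{2a+\kappa-k}$. To obtain it, subtract from the kernel $\log|\zeta-\zeta'|^2$ its Taylor polynomial of degree $\lfloor2a+\kappa\rfloor$ in $\zeta$. Then
\begin{equation}\label{e:loc}
\vp=p|\zeta|^{2a}-(s-1)\log|\zeta|^2+(pv-u)+\text{harmonic}.
\end{equation}
Choose a smooth radial $f$ with $dd^cf>0$ and $f=|\zeta|^{2a}$ for $|\zeta|\geq1$. Let $N\ve^{2a}=T$ and
\[
\tp=\vp+\vartheta(\zeta/\ve)\Big(p\ve^{2a}f(\zeta/\ve)-p|\zeta|^{2a}+(s-1)\log|\zeta/\ve|^2-(pv-u)\Big).
\]
For $|\zeta|\leq\ve$ we have $dd^c\tp=p\ve^{2a}dd^c(f(\zeta/\ve))$. For $|\zeta|\geq\ve$ the form $dd^c\tp$ equals $p\omega$ up to a relative error $O(\ve^\kappa+1/T)$, with the corresponding bound on first derivatives. So $\tp$ is admissible.
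\end{proof}

\subsection{The spectral gap}
Let $M$ be the plane with weight $|z|^2$, or the sphere with the round weight. An $n$-particle \emph{state} is an $L^2$ section on $M^n$, symmetric if $m$ is even and antisymmetric if $m$ is odd. Let $P$ be the Bergman projection in one variable. In two variables, let $\pi$ be the orthogonal projection onto the holomorphic sections orthogonal to all holomorphic sections divisible by $(z_1-z_2)^m$.

Condition (C) means that there is $\gamma>0$ such that every holomorphic state $F$ satisfies
\begin{equation}\label{e:gap}
\gamma\dist\big(F,\{\text{holomorphic states divisible by }\Psi_n\}\big)^2\leq\sum_{i<j}\|\pi_{ij}F\|^2 .
\end{equation}
This is required on the plane for all $n$, and on the sphere for all large $n=N$. On the sphere the subspace on the left is $\C\Psi_N$.

\begin{Theorem}[\cite{OA}]\label{T:OA}
Condition (C) holds for $m=3$.
\end{Theorem}

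The spherical and planar statements, with $\gamma=1/5$, are \cite[Corollaries 1.2 and 1.3]{Gao}. Another proof on the sphere is given in \cite{SK}.

\subsection{Local constraints}
States are defined in the same way for any weight. A state \emph{satisfies the constraint} in an open set $V$ if, once the particles outside $V$ are frozen, it is holomorphic in the remaining $k$ variables and divisible by $\Psi_k$. Such states form a closed subspace. Let $\Pi_V$ be the projection onto its orthogonal complement, and let $n_V$ be the number of particles in $V$.

The space of states is a direct sum, over the values of $n_V$, of tensor products of states on $V$ and on its complement. The operator $\Pi_V$ acts on the first factors only. Hence it commutes with $\Pi_{V'}$ if $V\cap V'=\emptyset$, and with functions of the particles outside $V$. Also $\Pi_V\Psi_N=0$, and $\Pi_V\leq\Pi_{V'}$ if $V\subset V'$.

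Let $\beta_V$ be the Bergman density of $V$, that is, $e^{-\vp}$ times the diagonal of the reproducing kernel of the holomorphic functions in $L^2(V,e^{-\vp}dA)$.

\begin{Lemma}\label{L:dens}
If $\|\psi\|=1$ and $\Pi_V\psi=0$, then the $k$-point correlation function of $|\psi|^2$ is at most $\prod_{i\leq k}\beta_V(z_i)$ on $V^k$. Hence, for $f\geq0$ supported in $V$,
\[
\E\prod_i(1+f(z_i))\leq\exp\int f\beta_V\,dA .
\]
\end{Lemma}

\begin{proof}
Freeze the particles outside $V$. This leaves a holomorphic state $F$ on $V^n$ which vanishes on the diagonals. Let $e_i$ project the $i$-th variable onto the reproducing kernel at $x\in V$. These projections commute, and $e_ie_jF=0$ for $i\neq j$. So $\sum\|e_iF\|^2\leq\|F\|^2$, that is,
\[
n\,e^{-\vp(x)}\|F(x,\cdot)\|^2\leq\beta_V(x)\|F\|^2 .
\]
Now repeat with $F(x,\cdot)$. The last assertion follows by expanding the product.
\end{proof}

This lemma turns weak estimates into pointwise ones. Let $\vp$ be tame. Cover $X$ by discs of size comparable to $1$, with rescaled coordinates and with frames in which $\tp$ is bounded. On a product of such discs, a correlation measure of $\mu_\vp$ has the form $\mathcal R(z,z)\prod e^{-\vp}dA$. The kernel $\mathcal R(z,z')$ is positive semidefinite, holomorphic in $z$ and antiholomorphic in $z'$. It is bounded by Lemma \ref{L:dens}, so all its derivatives are bounded on smaller discs.

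Suppose that two such measures, or products of them, have the same local weight and differ by $O(N^{-\infty})$ in total variation. By interpolation, their functions $\mathcal R(z,z)$ differ by $O(N^{-\infty})$ in $C^1$. Estimates for correlation functions are always meant in this sense.

\section{Decay of correlations}\label{S:decay}

From now on we assume (C). We first localize \eqref{e:gap}, then deduce a gap for every admissible weight, and finally prove clustering.

\subsection{Estimates in the two models}
Let $\ell$ be large, and let $n$ and $R\geq\ell^2$ be bounded by a fixed power of $\ell$. We write $dx$ for the magnetic area on $M$.

\begin{Lemma}\label{L:model}
Let $\psi$ be an $n$-particle state of norm $1$ on $M$. Suppose that on its support every ball of radius $\ell$ contains at most $C\ell^3$ particles. Put $\mathcal E(V)=\int_V\|\Pi_{B(x,\ell)}\psi\|^2dx$.

(a) On the round sphere with $n=N$, we have $\dist(\psi,\C\Psi_N)^2\leq C\ell^6\mathcal E(M)+O(\ell^{-\infty})$.

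(b) On the plane, we have $\|\Pi_{D_{2R}}\psi\|^2\leq C\ell^6\big(\mathcal E(D_{5R+\ell})+R^{-2}\big)$.
\end{Lemma}

\begin{proof}
{\em Step 1.} Let $B=B(x,\ell)$. Let $q_x$ be the projection onto the orthogonal complement of the holomorphic functions in $L^2(B)$. Let $q'_x$ be the projection onto the orthogonal complement, in $L^2(B\times B)$, of the holomorphic functions divisible by $(z_1-z_2)^m$. Then
\begin{equation}\label{e:q}
\sum_i(q_x)_i\leq n_B\Pi_B,\qquad\sum_{i<j}(q'_x)_{ij}\leq n_B^2\,\Pi_B ,
\end{equation}
because the left sides vanish on $\ker\Pi_B$ and are bounded by $n_B$ and $n_B^2$.

The kernel of $P$ has Gaussian decay. Cut it off at distance $\ell/2$ and multiply it by a suitable constant $1+O(\ell^{-\infty})$. By rotational symmetry, the new operator reproduces $f$ at $z$ whenever $f$ is holomorphic on $B(z,\ell/2)$. By Schur's test, it differs from $P$ by $O(\ell^{-\infty})$ in norm. Applying it on each ball $B(x,\ell/2)$ and integrating in $x$ gives
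\begin{equation}\label{e:one}
\|(1-P)f\|^2_{L^2(V)}\leq C\int_{V^\ell}\|q_xf\|^2dx+O(\ell^{-\infty})\|f\|^2 .
\end{equation}

\smallskip

{\em Step 2.} On the sphere put $\chi=1$. On the plane let $0\leq\chi\leq1$ equal $1$ on $D_{3R}$ and vanish outside $D_{4R}$, with $|D^k\chi|\leq CR^{-k}$ for $k\leq2$. We claim that
\begin{equation}\label{e:two}
\sum_{i<j}\|\pi_{ij}\chi(z_i)\chi(z_j)\psi\|^2\leq C\ell^6\big(\mathcal E(D_{5R})+R^{-2}\big)
\end{equation}
on the plane, and that on the sphere the left side is at most $C\ell^6\mathcal E(M)+O(\ell^{-\infty})$.

Let $e_{x,k}$ be the unit vector obtained by moving $(z_1-z_2)^k$ to $x$ with a magnetic translation or a rotation. By Schur's lemma,
\[
\|\pi f\|^2\leq C\sum_{k<m}\int|\langle f,e_{x,k}\rangle|^2dx .
\]
If $f$ has parity $(-1)^m$, only terms with $k\leq m-2$ contribute. The vectors $e_{x,k}$ have Gaussian decay, so by Schur's test we may restrict them to $B\times B$ at a total cost $O(\ell^{-\infty})\|f\|^2$.

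Rotate both variables about $x$. Then $e_{x,k}$ has angular momentum $k$. A holomorphic function divisible by $(z_1-z_2)^m$, multiplied by the first order Taylor polynomial of $\chi\otimes\chi$ at $(x,x)$, contains only angular momenta $\geq m-1$. So these two are orthogonal on $B\times B$. Consequently
\[
|\langle(\chi\otimes\chi)f,e_{x,k}\rangle_{B\times B}|\leq C\|q'_xf\|+CR^{-2}\|f\|_{L^2(B\times B)},
\]
and the last term is absent on the sphere. Square, integrate over those $x$ for which $B$ meets the support of $\chi$, and sum over pairs. The claim follows from \eqref{e:q} and $n_B\leq C\ell^3$.

We have $\|\psi-P^{\otimes n}\psi\|^2\leq\sum_i\|(1-P)_i\psi\|^2$. Part (a) now follows from \eqref{e:q}, \eqref{e:one}, the claim, and \eqref{e:gap} applied to $P^{\otimes n}\psi$.

\smallskip

{\em Step 3.} We prove (b). Let $P'$ be the Bergman projection of $D=D_{5R}$. We show that every state $\psi$ on $D^{n'}$ with $n'\leq n$ satisfies
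\begin{equation}\label{e:ext}
\|\Pi_{D_{2R}}\psi\|^2\leq C\sum_i\|(1-P')_i\psi\|^2+C\sum_{i<j}\|\pi_{ij}\chi(z_i)\chi(z_j)\psi\|^2+O(\ell^{-\infty})\|\psi\|^2 .
\end{equation}
This suffices. Indeed, we freeze the particles outside $D$ and use \eqref{e:q}--\eqref{e:two}, together with $\|(1-P')(f|_D)\|\leq\|(1-P)f\|_{L^2(D)}$.

Let $\mathcal B$ be the range of $P$, and let $J=P\chi$. Consider the isometry
\[
\iota=\big(J,(1-J^*J)^{1/2}\big):L^2(D)\to\mathcal B\oplus L^2(D).
\]
Decompose $\iota^{\otimes n'}\psi$ according to the set $I$ of variables that lie in the summand $\mathcal B$. Project each component onto the functions divisible by $\prod_{i<j\in I}(z_i-z_j)^m$, and call the result $\Phi$. It has the same symmetry as $\psi$. Applying \eqref{e:gap} in the variables $I$ and summing over $I$ gives
\[
\gamma\|\iota^{\otimes n'}\psi-\Phi\|^2\leq\sum_{i<j}\|\pi_{ij}J_iJ_j\psi\|^2=\sum_{i<j}\|\pi_{ij}\chi(z_i)\chi(z_j)\psi\|^2 .
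\]

We return to $D$ by the contraction $\Gamma_0=P'\iota^*$, which satisfies $\Gamma_0\iota=P'$. Define $\Gamma(f,g)$ to be $f$ on $D_{2R}$ and $\Gamma_0(f,g)$ on $D\setminus D_{2R}$. We claim that $\|\Gamma-\Gamma_0\|=O(\ell^{-\infty})$. By duality we must show $\iota P'u=(Pu,0)+O(\ell^{-\infty})$ for unit vectors $u$ supported in $D_{2R}$. Apply \eqref{e:one} with $V=D_{2R}$ to holomorphic functions on $D$, extended by zero. This shows that $P'u=(Pu)|_D+O(\ell^{-\infty})$. Since $Pu$ has norm $O(\ell^{-\infty})$ outside $D_{3R}$, we get $JP'u=Pu+O(\ell^{-\infty})$. The second component of $\iota P'u$ is then $O(\ell^{-\infty})$ because $\iota$ is an isometry. This proves the claim.

The state $\Gamma^{\otimes n'}\Phi$ satisfies the constraint in $D_{2R}$, since a variable in $D_{2R}$ sees only the summand $\mathcal B$. Finally,
\[
\|\psi-\Gamma^{\otimes n'}\Phi\|\leq\|\psi-P'^{\otimes n'}\psi\|+\|\iota^{\otimes n'}\psi-\Phi\|+O(\ell^{-\infty})\|\psi\| ,
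\]
which proves \eqref{e:ext}.
\end{proof}

\subsection{A gap for admissible weights}
Let $\vp$ be admissible, let $\Psi=\Psi_N/\|\Psi_N\|$, and put $\ell(x)=r(x)^{1/50}$. A \emph{parent Hamiltonian} is a finite sum $H=\sum_Sw_S\Pi_S$ over open sets $S$, with $w_S\geq0$, such that for all $x\in X$:
\begin{itemize}
\item[(i)] if $x\in S$, then $\diam S\leq50\ell(x)$ and $w_S\leq2\ell(x)^{10}$;
\item[(ii)] the ball $B(x,100\ell(x))$ meets at most $k_0=10^5$ of the sets;
\item[(iii)] the sum of the $w_S$ with $S\supset B(x,10\ell(x))$ is at least $\frac12\ell(x)^{10}$.
\end{itemize}
We obtain a \emph{standard} one from a maximal disjoint family of balls $B(x,\ell(x))$, by taking $S=B(x,20\ell(x))$ and $w_S=\ell(x)^{10}$. It satisfies (i)--(iii) with room to spare. Write $H_V=\sum_{S\subset V}w_S\Pi_S$.

\begin{Lemma}\label{L:local}
Let $H$ be a parent Hamiltonian, $\ell=\ell(x)$ and $\ell^7\leq R\leq10^{22}\ell^7$. Then
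\begin{equation}\label{e:local}
\Pi_{B(x,R)}\leq C\ell^{-2}H_{B(x,10R)}+R^{-1}\Pi_{B(x,10R)} .
\end{equation}
If $\vp$ is the round weight, then $H\geq1$ on $\Psi^\perp$.
\end{Lemma}

\begin{proof}
Use the chart \eqref{e:chart} on $D_{8R}$, and let $D(z,t)$ denote coordinate discs. For a unit vector $\psi$ put $e(z)=\ell^{-10}\sum_{S\ni z}w_S\|\Pi_S\psi\|^2$. By (i) and (iii),
\[
\|\Pi_{D(z,3\ell)}\psi\|^2\leq Ce(z),\qquad\int_{D_{7R}}e\,dA\leq C\ell^{-8}\langle H_{B(x,10R)}\psi,\psi\rangle .
\]
Cut $D_{6R}$ into cells by a square grid of mesh $\ell/2$. Let $1_K$ be the indicator of the event that the cell $K$ contains at most $\ell^3$ particles. If $K$ meets $D(z,\ell)$, then Lemma \ref{L:dens}, applied to $(1-\Pi_{D(z,3\ell)})\psi$, gives
\[
\|(1-1_K)\psi\|^2\leq Ce(z)+2^{-\ell^3}e^{C\ell^2}.
\]
The indicators of the other cells commute with $\Pi_{D(z,\ell)}$. So $\psi'=\psi\prod_K1_K$ satisfies
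\[
\|\psi-\psi'\|^2\leq C\int_{D_{7R}}e\,dA+O(\ell^{-\infty}),\qquad\|\Pi_{D(z,\ell)}\psi'\|^2\leq Ce(z)+O(\ell^{-\infty}).
\]

Freeze the particles of $\psi'$ outside $D_{6R}$. There remain $n\leq CR^2\ell$ particles, and $nR^3/r(x)=O(\ell^{-14})$. By \eqref{e:chart}, replacing $\vp$ by $|\xi|^2$ changes norms by a bounded factor. The constraint subspaces do not depend on the weight, so distances to them also change only by a bounded factor. Extend by zero and apply Lemma \ref{L:model}(b). We obtain
\[
\|\Pi_{B(x,R)}\psi\|^2\leq C\ell^6\Big(\int_{D_{7R}}e\,dA+R^{-2}\Big)\leq C\ell^{-2}\langle H_{B(x,10R)}\psi,\psi\rangle+R^{-1}.
\]
Conjugating this operator inequality by $\Pi_{B(x,10R)}$ gives \eqref{e:local}.

For the round weight, make the same truncation on all of $X$, with $\ell=\min\ell(x)$ and the Voronoi cells of an $\ell/2$-net. Lemma \ref{L:model}(a) gives $1\leq C\ell^{-2}\langle H\psi,\psi\rangle+O(\ell^{-\infty})$ for unit vectors $\psi\perp\Psi$.
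\end{proof}

\begin{Theorem}\label{T:gap}
If $\vp$ is admissible and $H$ is a standard parent Hamiltonian, then $H\geq1$ on $\Psi^\perp$.
\end{Theorem}

\begin{proof}
{\em Step 1.} We show that no parent Hamiltonian has spectrum in $(\frac12,1)$. Let $R(x)=\ell(x)^7$. This function varies slowly, so we can choose points $z$ such that the balls $B(z,R(z)/4)$ cover $X$ and the balls $B(z,10^{22}R(z))$ have bounded overlap. Choose $\chi_z\geq0$ supported in $B(z,R(z)/2)$, with $\sum\chi_z^2=1$ and $|\nabla\chi_z|\leq C/R(z)$. Pick a point $x_S$ in each $S$, and put
\[
H_z=\sum_S\chi_z(x_S)w_S\Pi_S,\qquad\Pi_z=\Pi_{B(z,R(z))}.
\]
We have $H_z\Pi_z=H_z$, $(H_z-\Pi_z)^2\geq0$ and $\sum\chi_z\geq1$. Hence
\[
2H\leq2\sum_zH_z\leq\sum_zH_z^2+\sum_z\Pi_z .
\]
Let $\ell_0=\min\ell$. Iterate \eqref{e:local} $22$ times, note that $R^{-22}\leq r^{-3}$, and use \eqref{e:r}. This gives
\[
\sum_z\Pi_z\leq C\ell_0^{-2}H+CT^{-1/2}.
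\]
Next,
\[
H^2-\sum_zH_z^2=\sum_{S,S'}\eta_{SS'}\,w_Sw_{S'}\Pi_S\Pi_{S'},\qquad\eta_{SS'}=\frac12\sum_z\big(\chi_z(x_S)-\chi_z(x_{S'})\big)^2 .
\]
Disjoint pairs contribute nonnegative operators. For intersecting pairs we have $\eta_{SS'}\leq C\ell(x_S)^{-12}$ and $\Pi_S\Pi_{S'}+\Pi_{S'}\Pi_S\geq-\Pi_S-\Pi_{S'}$. So $\sum H_z^2\leq H^2+C\ell_0^{-2}H$.

For large $T$ we conclude that $2H\leq H^2+\frac12H+\frac12$. This is the inequality $(H-\frac12)(H-1)\geq0$.

\smallskip

{\em Step 2.} Fix $N$ and follow the standard path $\vp_t$. Identify the Hilbert spaces by multiplication with $\prod_ie^{-\vp_t(z_i)/2}$. For a fixed set $S$, the projection $\Pi_S$ is then norm continuous in $t$.

The sets and coefficients of a standard Hamiltonian at $t_0$ define a parent Hamiltonian at all nearby $t$. Its convex combinations with a standard Hamiltonian at $t$ are again parent Hamiltonians. By Step 1, the rank of the spectral projection of a standard Hamiltonian onto $[0,\frac12]$ is therefore independent of choices and locally constant in $t$. It equals $1$ for the round weight, by Lemma \ref{L:local}. Since $H\Psi=0$, the theorem follows.
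\end{proof}

\subsection{Clustering}

\begin{Theorem}\label{T:clus}
Let $\vp$ be admissible, let $K$ be compact, and suppose that $r\leq Ct$ on $K$. If $\Pi_{X\setminus K}\psi_1=0$ and $\Pi_{K^t}\psi_2=0$, then
\[
|\langle\psi_1,\psi_2\rangle-\langle\psi_1,\Psi\rangle\langle\Psi,\psi_2\rangle|\leq C'e^{-\sqrt t}\,\|\psi_1\|\,\|\psi_2\| .
\]
\end{Theorem}

\begin{proof}
We follow \cite{AALV,AAV}. We may assume $\psi_1\perp\Psi$. Divide the sets of a standard $H$ into at most $k_0$ layers of disjoint sets, and number them layer by layer as $S_1,S_2,\ldots$. Given $\phi_0$, put $\phi_i=(1-\Pi_{S_i})\phi_{i-1}$, and let $\mathcal D\phi_0$ be the last of these vectors.

We have $\Pi_{S_i}\phi_i=0$. At a later step $j$, the norm $\|\Pi_{S_i}\phi_j\|$ can increase only if $S_j$ meets $S_i$, and then by at most $\|\Pi_{S_j}\phi_{j-1}\|$. Squaring and summing gives
\begin{equation}\label{e:DL}
\sum_S\|\Pi_S\mathcal D\phi_0\|^2\leq k_0^2\sum_j\|\Pi_{S_j}\phi_{j-1}\|^2=k_0^2\big(\|\phi_0\|^2-\|\mathcal D\phi_0\|^2\big).
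\end{equation}

Call $S$ \emph{excited} in $\phi$ if $\Pi_S\phi\neq0$. The sets excited in $\psi_1$ meet $K$. In each layer only the excited sets act, and a newly excited set must meet one of them. Let $\ell_*=\sup_{K^t}\ell\leq Ct^{1/50}$. During the first $k=\lfloor ct/\ell_*\rfloor$ applications of $\mathcal D$ to $\psi_1$, all excited sets therefore stay in $K^t$.

This has two consequences. First, $\langle\mathcal D^k\psi_1,\psi_2\rangle=\langle\psi_1,\psi_2\rangle$. Second, all the iterates are orthogonal to $\Psi$, so Theorem \ref{T:gap} and \eqref{e:DL} give at each application
\[
\|\mathcal D\phi\|^2\leq\langle H\mathcal D\phi,\mathcal D\phi\rangle\leq C\ell_*^{10}\big(\|\phi\|^2-\|\mathcal D\phi\|^2\big).
\]
Thus $\|\mathcal D^k\psi_1\|\leq C\exp(-ct/\ell_*^{11})\|\psi_1\|\leq C'e^{-\sqrt t}\|\psi_1\|$.
\end{proof}

A symmetric function $G$ on $X^N$ is \emph{holomorphic in $V$} if, once the particles outside $V$ are frozen, it is holomorphic in the others. This includes all functions of the particles outside $V$.

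\begin{Corollary}\label{C:clus}
Let $\vp$ be tame, $t\geq N^c$ and $r\leq Ct$ on $K$. Suppose that each cap is contained in $K$ or disjoint from $K^t$. Let $F$ depend only on the particles in $K$, let $G$ be holomorphic in $K^t$, and let $|F|,|G|\leq N^C$. Then $\Cov_\vp(F,G)$ and $\Cov_\vp(F,\overline G)$ are $O(N^{-\infty})$. Moreover, replacing $\vp$ by $\tp$ on the caps outside $K$ changes $\E_\vp F$ by $O(N^{-\infty})$.
\end{Corollary}

\begin{proof}
The density of $\mu_\vp$ with respect to $\mu_{\tp}$ is proportional to $\prod_ie^{(\tp-\vp)(z_i)}=W'W''$. Here $W'$ comes from the caps in $K$, and $W''$ from the others. Since $s_j>0$, Lemma \ref{L:dens} bounds $W'$, $W''$ and $W'W''$ in $L^q(\mu_{\tp})$ for some $q>1$. By the same lemma and Jensen's inequality, their means are bounded below.

Truncating $W'$ and $W''$ at height $e^{\sqrt t/4}$ therefore causes errors $O(N^{-\infty})$. After truncation, Theorem \ref{T:clus} applies to $\overline FW'\Psi$ and $GW''\Psi$. Hence
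\[
\E_{\tp}(FGW'W'')=\E_{\tp}(FW')\,\E_{\tp}(GW'')+O(N^{-\infty}).
\]
Use this also with $F$ or $G$ replaced by $1$, and with $F$ replaced by $\overline F$.
\end{proof}

\section{Proof of main results}\label{S:main}

We first show that the law of the particles in a disc depends only on the geometry of that disc. We then prove Theorems \ref{T:1} and \ref{T:2}.

\begin{Proposition}\label{P:loc}
Let $\vp,\vp'$ be tame weights for $N$ particles, each with a cap at $x_1=0$ and with the same $a_1=a$ and $\ve_1$. Let $\tau$ be a biholomorphism between fixed neighborhoods of $0$, with $\tau(0)=0$. Suppose that $\vp'\circ\tau-\vp$ and $\tp'\circ\tau-\tp$ equal the same harmonic function on $\{|z|<\delta\}$, where $\delta$ is small and $N\delta^{2a}\geq N^c$. If $|F|\leq N^C$ and $F$ depends only on the particles in $\{|z|\leq\delta/100\}$, then
\[
\E_\vp F=\E_{\vp'}(F\circ\tau^{-1})+O(N^{-\infty}).
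\]
\end{Proposition}

\begin{proof}
Below we use Corollary \ref{C:clus} with $K$ a disc about $0$ and $t$ a small multiple of $(N\delta^{2a})^{1/2}$.

\smallskip

{\em Step 1.} We reduce to $\tau=\mathrm{id}$. After a M\"obius transformation, $\tau'(0)=1$. For a small fixed $\delta_0\geq\delta$, the maps
\[
\tau_\theta(z)=z+\theta\,\vartheta(z/\delta_0)(\tau(z)-z),\qquad0\leq\theta\leq1,
\]
are diffeomorphisms of $X$, holomorphic on $V=\{|z|<\delta_0\}$. Put
\[
\Omega_\theta(z,w)=\log\Big|\frac{\tau_\theta(z)-\tau_\theta(w)}{z-w}\Big|^2,\qquad\vp_\theta(\tau_\theta(z))=\vp(z)+\int\Omega_\theta(z,w)\,dd^c\vp(w).
\]
Then $dd^c\vp_\theta=(\tau_\theta)_*dd^c\vp$. Transporting $\tp$ in the same way shows that $\vp_\theta$ is tame. The pull-back of $\mu_{\vp_\theta}$ by $\tau_\theta$ is proportional to $e^{\mathcal S_\theta}\mu_\vp$, where
\[
\mathcal S_\theta=m\sum_{i<j}\Omega_\theta(z_i,z_j)-\sum_i\int\Omega_\theta(z_i,w)\,dd^c\vp(w)+\sum_i\log\operatorname{Jac}\tau_\theta(z_i).
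\]
Now $\partial_\theta\Omega_\theta=2\re\frac{\dot\tau_\theta(z)-\dot\tau_\theta(w)}{\tau_\theta(z)-\tau_\theta(w)}$. The quotient is bounded, and it is holomorphic in whichever of its variables lie in $V$. Also $\partial_\theta\log\operatorname{Jac}\tau_\theta=2\re(\dot\tau'_\theta/\tau'_\theta)$ on $V$. Hence $\partial_\theta\mathcal S_\theta=\re G$, where $G=O(N^2)$ is holomorphic in $V$. By Corollary \ref{C:clus},
\[
\partial_\theta\E_{\vp_\theta}(F\circ\tau_\theta^{-1})=\Cov_{\vp_\theta}(F\circ\tau_\theta^{-1},\re G\circ\tau_\theta^{-1})=O(N^{-\infty}).
\]
We may thus replace $\vp$ by $\vp_1$. Then $\tau=\mathrm{id}$, the hypothesis holds on $\{|z|<\delta/2\}$, and $F$ depends on the particles in $\{|z|\leq\delta/50\}$.

\smallskip

{\em Step 2.} By Corollary \ref{C:clus} we may remove all caps except the one at $0$. Follow the standard path from $\tp$, but keep $\ve_1$ fixed. This gives densities $b_\theta$, running from $b$ to a multiple of $\lambda_1^{2a-2}$. With $\chi=\vartheta(8z/\delta)$, replace them by
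\[
\chi b+c_\theta(1-\chi)b_\theta ,
\]
where $c_\theta\asymp1$ keeps the total mass fixed. This defines a path of admissible weights $\tp_\theta$, to which we add the fixed function $\vp-\tp$ on the cap.

The function $\partial_\theta\tp_\theta$, normalized to have mean zero, is $O(N^C)$ and is harmonic on $\{|z|<\delta/8\}$. So $\sum_i\partial_\theta\tp_\theta(z_i)$ is the real part of a polynomially bounded function holomorphic in $\{|z|<\delta/16\}$. By Corollary \ref{C:clus}, $\E F$ changes by $O(N^{-\infty})$ along the path. The paths starting from $\vp$ and $\vp'$ end at the same measure, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:1}]
{\em Step 1.} We construct $\cL_{a,\nu}$. Fix a rotation invariant metric $\omega^0$ of area $1$, smooth away from $0$ and equal to $dd^c|z|^{2a}$ near $0$. Put the flux $\nu$ at $0$, and let $\mu_N^0$ be the resulting measure. We read each $\mu_N^0$ in its own coordinate $Z=p^{1/(2a)}z$. Let $|F|\leq N^C$, and let $F$ depend only on the particles in $\{y\leq cN\}$, with $c$ small.

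By Lemma \ref{L:dens} there is a fixed disc $V$ about $0$ such that the number $G$ of particles outside $V$ satisfies $\E^0_{N+1}G\geq N/2$. Condition $\mu^0_{N+1}$ on a particle at $x\notin V$. The other $N$ particles then form a Laughlin state for $\omega^0$, with an additional flux $-m$ at $x$. By Lemma \ref{L:tame} and Proposition \ref{P:loc}, with $\tau$ a dilation, the conditional mean of $F$ is $\E_N^0F+O(N^{-\infty})$, uniformly in $x$. Integrating over $x$,
\[
\E_{N+1}^0(FG)=\E_N^0F\cdot\E_{N+1}^0G+O(N^{-\infty}).
\]
Comparing with Corollary \ref{C:clus}, we get $\E^0_{N+1}F=\E_N^0F+O(N^{-\infty})$.

These errors are summable. So $\mu_N^0$ converges in total variation on bounded sets to a rotation invariant process $\cL_{a,\nu}$. Taking for $F$ sums over $k$-tuples of particles, we see that the correlation functions of $\mu_N^0$ and $\cL_{a,\nu}$ agree up to $O(N^{-\infty})$ on $\{y\leq cN\}$.

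\smallskip

{\em Step 2.} Let (A) and (B) hold. Proposition \ref{P:loc} and Step 1 give:
\begin{equation}\label{e:flat}
\begin{gathered}
\text{if $u_j=0$, the correlation functions of $\mu_N$ and $\cL_{a_j,\nu_j}$}\\
\text{agree up to $O(N^{-\infty})$ on $\{y\leq cN\}$.}
\end{gathered}
\end{equation}
In general, use \eqref{e:loc} and put $\vp'=\vp-\vartheta(\zeta/\delta)(pv-u)$, where $N\delta^{2a}=N^c$. The proof of Lemma \ref{L:tame} shows that $\vp'$ is tame. It is exactly conical on $\{|\zeta|<\delta\}$, so Proposition \ref{P:loc} shows that $\mu_{\vp'}$ converges to $\cL_{a_j,\nu_j}$.

The difference $\vp-\vp'$ is supported in $V=\{|\zeta|<2\delta\}$ and is bounded by $\eta=CN^c\delta^\kappa$. For small $c$ we have $\eta N^c\to0$. By Lemma \ref{L:dens},
\[
\E_{\vp'}\big|e^{\sum(\vp'-\vp)(z_i)}-1\big|\leq\E_{\vp'}e^{\eta n_V}-1\leq e^{C\eta N^c}-1\to0 .
\]
Thus $\mu_\vp-\mu_{\vp'}\to0$ in total variation. The moment and derivative bounds from Lemma \ref{L:dens} now give the locally uniform convergence of $P_N/p$.

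\smallskip

{\em Step 3.} We study $\cL_{a,\nu}$ at infinity. Apply \eqref{e:flat} at two regular points of a flat region, at distance $O(p^{-1/2})$ from each other. It follows that $\cL_{1,0}$ is invariant under translations as well as rotations. So it has a constant intensity $\rho_\infty$, and its truncated pair function has the form $g(\xi-\xi')$ with $g$ radial.

Given $Z$ with large $y$, choose $N\asymp y$ so that $Z$ corresponds to a point of a small fixed flat annulus of $\omega^0$. Apply \eqref{e:flat} to $\mu_N^0$, both at the tip and at this point. In the flat coordinate $\xi=Z^a$ we obtain:
\begin{equation}\label{e:far}
\begin{gathered}
\text{within distance $c\sqrt y$ of $Z$, the correlation functions}\\
\text{of $\cL_{a,\nu}$ and $\cL_{1,0}$ agree up to $O(y^{-\infty})$.}
\end{gathered}
\end{equation}
Let $\rho^T$ be the truncated pair function of $\cL_{a,\nu}$. Corollary \ref{C:clus} for the same $N$ gives
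\begin{equation}\label{e:trunc}
\rho^T(Z,Z')=O(y^{-\infty})\quad\text{if $|Z'|\leq|Z|$ and }\dist(Z,Z')\geq c\sqrt y .
\end{equation}
In particular $g$ decreases rapidly, and $\rho_{a,\nu}=\rho_\infty+O(y^{-\infty})$.

Finally, apply \eqref{e:flat} at all points of a flat conical sphere, such as a regular tetrahedron, and integrate. We get $N=p\rho_\infty+O(1)$, so $\rho_\infty=1/m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
We derive identities for $\mu_N^0$ and let $N\to\infty$. Let one variable stay in a bounded set. Then the truncated pair function of $\mu_N^0$ is $\rho^T+O(N^{-\infty})$ when the other variable lies in $\{y\leq cN\}$, and is $O(N^{-\infty})$ otherwise, by Corollary \ref{C:clus}. Together with \eqref{e:trunc}, this justifies the passages to the limit below. We write $z$ for $Z$, and $s=a-\nu$. In $\{y\leq cN\}$ we have $z\partial\vp=ay-s+1$.

\smallskip

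{\em Step 1.} We first recover the Stillinger--Lovett rules
\begin{equation}\label{e:SL}
\int g\,dA=\int|\xi|^2g(\xi)\,dA=-\frac1m\,.
\end{equation}
Take $a=1$, $\nu=0$ and $F=\sum f(z_i)$, with $f$ smooth and compactly supported. The first rule follows from $\Cov(F,N)=0$. Since $\Psi_N$ is homogeneous, integration by parts along $\sum z_i\partial_i$ gives
\[
\Cov\Big(F,\sum_iz_i\partial\vp(z_i)\Big)=\E\sum_iz_i\partial f(z_i).
\]
By the first rule and the radial symmetry of $g$, the left side tends to $\int f\,dA\int|\xi|^2g\,dA$. The right side tends to $-\frac1m\int f\,dA$.

\smallskip

{\em Step 2.} Return to general $a,\nu$. Let $\chi=\vartheta(y/Y)$, and let $\chi'$ be its derivative in $y$. Put $v=z\chi$. Integration by parts along $\sum v(z_i)\partial_i$ gives the Ward identity
\[
\E\sum_i(\partial v-v\partial\vp)(z_i)+\frac m2\,\E\sum_{i\neq j}\frac{v(z_i)-v(z_j)}{z_i-z_j}=0 .
\]
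There is no boundary term at $0$, because $s>0$.

Let $n(y)$ be the expected number of particles with $|z|^{2a}\leq y$. We have $\partial v-v\partial\vp=\chi(s-ay)+ay\chi'$. Split the pair function into the product of the intensities and the truncated part. By Newton's theorem, the product contributes $m\int\chi n\,dn$. For the truncated part, write
\[
\frac{v(z)-v(w)}{z-w}=\frac{\chi(z)+\chi(w)}2+\frac{\chi(z)-\chi(w)}2\cdot\frac{z+w}{z-w}\,.
\]
Since $N$ is fixed, the first term integrates to $-\int\chi\,dn$. In the limit $N\to\infty$ we obtain
\begin{equation}\label{e:ward}
\int\Big[\chi\Big(s-\frac m2-ay+mn\Big)+ay\chi'\Big]dn+\frac m2\,\mathcal J=0,
\end{equation}
where, integrating with respect to the area form $dd^cy$ in each variable,
\[
\mathcal J=\frac12\iint(\chi(z)-\chi(w))\,\frac{z+w}{z-w}\,\rho^T(z,w).
\]

\smallskip

{\em Step 3.} We evaluate $\mathcal J$ as $Y\to\infty$. The factor in front of $\rho^T$ is bounded, and it vanishes unless one of the two points has $y\geq Y$. By \eqref{e:far} and \eqref{e:trunc} we may keep only pairs at distance at most $Y^{1/10}$. For these we may replace $\rho^T$ by $g(\xi-\xi')$, where $\xi=z^a$ and $\xi'=w^a$. With $t=\log(\xi/\xi')$,
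\begin{equation}\label{e:coth}
\frac{z+w}{z-w}=\coth\frac t{2a}=a\,\frac{\xi+\xi'}{\xi-\xi'}+\frac16\Big(\frac1a-a\Big)t+O(|t|^3).
\end{equation}
The remainder contributes $O(1/Y)$. For the other two terms the inner integral depends only on $|\xi|$, so the integral over the cone is $a$ times the corresponding integral over the plane. In the plane, antisymmetry and \eqref{e:SL} give
\[
\frac12\iint(\chi(\xi)-\chi(\xi'))\frac{\xi+\xi'}{\xi-\xi'}\,g
=\iint\chi(\xi)\Big(\frac{2\xi}{\xi-\xi'}-1\Big)g=\frac1m\int\chi\,dy .
\]
For nearby pairs, $t=(\xi-\xi')/\xi+O(|\xi-\xi'|^2/Y)$. Taylor's formula for $\chi$ and \eqref{e:SL} then give
\[
\iint(\chi(\xi)-\chi(\xi'))\,t\,g=-\frac1m\int\frac{\overline\partial\chi}{\xi}\,dA+o(1)=\frac1m+o(1).
\]
Therefore
\begin{equation}\label{e:J}
\frac m2\,\mathcal J=\frac{a^2}2\int\chi\,dy+\frac{1-a^2}{24}+o(1).
\end{equation}
The constant term, produced by the second term of \eqref{e:coth}, is the anomaly.

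\smallskip

{\em Step 4.} Write $n=ay/m+q(y)$, and let $Q=\int\sigma_{a,\nu}$ and $\mathcal M=\int y\,\sigma_{a,\nu}$. Then $q(0)=0$, $q$ tends to $Q$ rapidly, and $\int(q-Q)\,dy=-\mathcal M$. Substitute in \eqref{e:ward}, and use \eqref{e:J} and $\int y\chi'dy=-\int\chi\,dy$. The result is
\[
\frac am\Big(s-a-\frac m2(1-a)+mQ\Big)\int\chi\,dy-a\mathcal M+\Big(s-\frac m2\Big)Q+\frac m2Q^2+\frac{1-a^2}{24}=o(1).
\]
Since $\int\chi\,dy\to\infty$, its coefficient vanishes. This is the formula for $Q$. The remaining terms give
\begin{equation}\label{e:M}
a\mathcal M=a\Big(1-\frac m2\Big)Q-\frac m2Q^2+\frac{1-a^2}{24}\,.
\end{equation}
Inserting the value of $Q$ yields $\mathcal M=Q+\Delta$.
\end{proof}

\section{Applications}\label{S:appl}

We record what the theorems say in two standard situations.

\subsection{Metrics of constant curvature}
The spindle and the hyperbolic conical metrics considered in \cite{CKM} have the local form $(1+k|\zeta|^{2a})^{-2}dd^c|\zeta|^{2a}$ with $k$ constant, so they satisfy (A). For $m=1$, Theorem \ref{T:1} shows that \eqref{e:ML} is the profile at a cone point of every metric satisfying (A). For $m=3$ we obtain the following.

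\begin{Corollary}
At filling $1/3$, a cone point of angle $2\pi a$ without flux has
\[
\int\sigma_{a,0}=\frac{1-a}2\,,\qquad\int y\,\sigma_{a,0}=\frac{(1-a)(a-2)}{6a}\,.
\]
If $a\leq2$ and $a\neq1$, then $\rho_{a,0}$ takes values on both sides of $1/3$.
\end{Corollary}

Indeed, in this range the first integral is nonzero, while the second is zero or has the opposite sign. For the angle $2\pi/3$ of the cone in \cite{Sch}, the two moments are $1/3$ and $-5/9$.

\subsection{Quasi-holes}
Take $a=1$ and $\nu=-k$, for any real $k>-1$. Then $Q=-k/m$ and $\Delta=k(m-k)/(2m)$. In this case Theorem \ref{T:2} is the guest charge sum rule derived on physical grounds by \v Samaj \cite{Sa}. Two such points have $\Theta=-kk'/m$ in Theorem \ref{T:3}, which is the exponent responsible for fractional statistics. Derivations of the charge and statistics of quasi-holes at filling $1/3$, due to Peng and to Goel, are reported in \cite{MR}.

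\section{Riemann sphere with a flat conical metric}\label{S:flat}

Here we prove Theorem \ref{T:3}. The sum rules determine how the free energy depends on the points and the fluxes. Inserting a flux $-m$ then determines how it depends on $N$.

\begin{proof}[Proof of Theorem \ref{T:3}]
Put $\theta=1-m/2$, $G_k=\log|z-x_k|^2$ and $G_{jk}=G_k(x_j)$. We use the weight
\[
\vp=U+m\sum_kQ_kG_k-\theta\log b .
\]
It differs from the weight defining $\mathcal Z_N$ by the constant $\frac m2\log A$. So its partition function is $\mathcal Z'_N=A^{-mN/2}\mathcal Z_N$.

\smallskip

{\em Step 1.} Near $x_j$ there is a coordinate
\[
Z_j=e_j(z-x_j)\big(1+e'_j(z-x_j)+\cdots\big)
\]
such that $b\,dA=dd^cy_j$, where $y_j=|Z_j|^{2a_j}$. Comparing expansions gives
\begin{equation}\label{e:coord}
L_j:=\log|e_j|^2=\frac1{a_j}\Big(\log\frac A{a_j^2}-\sum_{k\neq j}\alpha_kG_{jk}\Big),\qquad
e'_j=-\frac1{1+a_j}\sum_{k\neq j}\frac{\alpha_k}{x_j-x_k}\,.
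\end{equation}
The function $U_j=U-y_j$ is harmonic near $x_j$, and $U_j(x_j)=U(x_j)$.

By \eqref{e:flat}, the intensity of $\mu_N$ is $\frac1mb\,dA+\sum_j\sigma_j$ up to $O(N^{-\infty})$. Here $\sigma_j$ is $\sigma_{a_j,\nu_j}$ in the coordinate $Z_j$, restricted to $\{y_j\leq cN\}$. Let the $x_j$ and $\nu_j$ vary along a path, with $N$ and the angles fixed. A dot denotes the derivative along the path at fixed $z$. Then
\begin{equation}\label{e:var}
\frac d{dt}\log\mathcal Z'_N=-\frac1m\int\dot\vp\,b\,dA-\sum_j\int\dot\vp\,\sigma_j+O(N^{-\infty}).
\end{equation}
All integrals are principal values at the $x_j$. The pole of $\dot\vp$ at $x_j$ has mean zero on circles, so the $C^1$ form of \eqref{e:flat} controls the error. For the same reason, the boundary terms on $\{|Z_j|=\eta\}$ that arise from differentiating under the integral sign, or from Green's formula below, are bounded by a positive power of $\eta$.

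Green's formula gives $\int\dot Ub\,dA=\int U\dot b\,dA$. Also $\int\dot G_j\,b\,dA=2\re(\dot x_j\partial U_j(x_j))$ and $\int\dot b\,dA=\dot p$. By the mean value property, $\int\dot U_j\,\sigma_j=Q_j\dot U_j(x_j)+O(N^{-\infty})$. So the first integral in \eqref{e:var}, together with the terms $\dot U_j$ in the second, contributes the derivative of
\[
\mathcal F_0=-\frac1{2m}\int Ub\,dA-\sum_jQ_jU(x_j)+\frac{\theta p}m\,.
\]

\smallskip

{\em Step 2.} We compute the remaining terms at $x_j$. Let $\langle\cdot\rangle$ denote the mean over a circle $|Z_j|=\mathrm{const}$, and put $\varkappa_j=2\re(\dot x_je'_j)$. As a function of $Z_j$,
\[
\dot Z_j=-\dot x_je_j+(\dot e_j/e_j-2\dot x_je'_j)Z_j+\cdots .
\]
We have $b=a_j^2|Z_j|^{2a_j-2}|dZ_j/dz|^2$ and $(z-x_j)^{-1}=e_j/Z_j+e'_j+O(Z_j)$. It follows that
\[
\langle\dot y_j/y_j\rangle=\langle\dot b/b\rangle=a_j(\dot L_j-2\varkappa_j),\qquad\langle\dot G_j\rangle=-\varkappa_j,\qquad\langle G_j\rangle=\log|Z_j|^2-L_j .
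\]
By \eqref{e:M},
\[
\gamma_j:=a_j(\theta Q_j-\mathcal M_j)=\frac m2Q_j^2-\frac{1-a_j^2}{24}\,.
\]
Define $\mathfrak c(a,\nu)$ by $\mathfrak c(a,0)=0$ and $\partial_\nu\mathfrak c=-\int\log|Z|^2\,\sigma_{a,\nu}$. Up to $O(N^{-\infty})$, the part $y_j+mQ_jG_j-\theta\log b$ of $\vp$ contributes
\[
\gamma_j(\dot L_j-2\varkappa_j)+mQ_j^2\varkappa_j+mQ_j\dot Q_jL_j+\dot\nu_j\partial_\nu\mathfrak c
=\frac d{dt}\big(\gamma_jL_j+\mathfrak c(a_j,\nu_j)\big)+\frac{1-a_j^2}{12}\,\varkappa_j .
\]
By \eqref{e:coord},
\[
\sum_j(1-a_j^2)\varkappa_j=-\frac d{dt}\sum_{j<k}\alpha_j\alpha_kG_{jk}.
\]
The parts $mQ_kG_k$ with $k\neq j$ are harmonic near $x_j$. Summed over $j$, they contribute $-m\frac d{dt}\sum_{j<k}Q_jQ_kG_{jk}$.

The space of parameters $(x_j,\nu_j)$ is connected, so we conclude that
\begin{equation}\label{e:F}
\log\mathcal Z'_N=\mathcal F+C_N+O(N^{-\infty}),
\end{equation}
where $C_N$ depends only on $N$, $m$ and the angles, and
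\[
\mathcal F=\mathcal F_0-\sum_{j<k}\Big(mQ_jQ_k+\frac{\alpha_j\alpha_k}{12}\Big)G_{jk}+\sum_j\big(\gamma_jL_j+\mathfrak c(a_j,\nu_j)\big).
\]

\smallskip

{\em Step 3.} Add a point $x_0$ with $a_0=1$. For $\nu_0=0$ this changes neither $\mathcal Z'_N$ nor $\mathcal F$. Hence \eqref{e:F} holds with the same $C_N$ for every $\nu_0<1$.

Take $\nu_0=-m$, and mark the corresponding $N$-particle quantities by a star. They have the same $p$ and $A$ as the system of $N+1$ particles without $x_0$, whose weight and functional we now call $\vp$ and $\mathcal F$. Then $\vp^*=\vp-mG_0$. By \eqref{e:flat}, the intensity of the larger system at $x_0$ is
\[
e^{-\vp(x_0)}\,\mathcal Z'^{\,*}_N/\mathcal Z'_{N+1}=\frac{b(x_0)}m\big(1+O(N^{-\infty})\big).
\]
Since $Q_0=-1$, $\gamma_0=m/2$ and $L_0=\log b(x_0)$,
\[
\mathcal F^*-\mathcal F=\vp(x_0)+\log b(x_0)+\mathfrak c(1,-m).
\]
Therefore $C_{N+1}-C_N=\mathfrak c(1,-m)+\log m+O(N^{-\infty})$. So $C_N$ is an affine function of $N$ up to $O(N^{-\infty})$.

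It remains to add $\frac{mN}2\log A$ to \eqref{e:F} and to insert \eqref{e:coord}. We have
\[
\frac{\gamma_j}{a_j}=-\Delta_j-\frac m2Q_j,\qquad N-\sum_jQ_j=\frac pm\,.
\]
The coefficient of $\log A$ is thus $\frac p2-\sum\Delta_j$. The coefficient of $G_{jk}$ is
\[
\alpha_k\Big(\Delta_j+\frac m2Q_j\Big)+\alpha_j\Big(\Delta_k+\frac m2Q_k\Big)-mQ_jQ_k-\frac{\alpha_j\alpha_k}{12}=\Theta_{jk}.
\]
This proves the theorem, with $f_m=1-\frac m2+\log m+\mathfrak c(1,-m)$.
\end{proof}

\end{document}
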